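\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dlog}{d\log}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Microlocal Theory of Divides and the Mutation Class of a Plane Curve Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
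We prove the main conjecture of Fomin, Pylyavskyy, Shustin and Thurston: two real morsifications of isolated plane curve singularities have mutation equivalent quivers if and only if the singularities have the same complex topological type. No hypothesis is made on the divides, the real forms or the number of branches. We associate a Legendrian front to an arbitrary divide. For a real morsification, we show that the quiver of the divide is the quiver of a seed on the moduli space of sheaves with singular support on this front, and that this moduli space is the Bott--Samelson variety of the singularity. We also show that this variety, without its cluster structure, determines the singularity.
\end{abstract}

\maketitle

\section{Introduction}

This article proves that the mutation class of the quiver of a real morsification is a complete invariant of the complex topological type of a plane curve singularity. This is the main conjecture of S.~Fomin, P.~Pylyavskyy, E.~Shustin and D.~Thurston \cite[Conjecture 5.5]{FPST}. The proof uses the microlocal theory of Legendrian links. The quivers of all real morsifications, of all real forms of a singularity, turn out to be seeds of one cluster structure on one moduli space of sheaves.

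The central construction attaches a front and a torus of sheaves to an arbitrary divide, together with one degeneration of these sheaves for each node and each region. The degenerations recover the quiver, and normal rulings allow us to follow the torus along a Legendrian isotopy.

\subsection{Scientific Context}
A real morsification of a real isolated plane curve singularity is a real nodal deformation with the maximal number of real hyperbolic nodes. Its real locus is a \emph{divide} $D$. The Dynkin diagram of $D$, due to N.~A'Campo and S.~Gusein-Zade, has a natural orientation and gives a quiver $Q(D)$. A complex singularity can have several real forms, each with many morsifications, and the resulting quivers can be very different. The conjecture of \cite{FPST} predicts that they differ exactly by mutations.

In \cite{FPST} the conjecture is proved for simple singularities. It is also shown there that topological equivalence implies mutation equivalence under two assumptions. The divides must be \emph{malleable}, meaning that triangle moves bring them to a form which can be scanned from left to right without turning back, and the resulting braids must be related by a positive isotopy. In the other direction, \cite{FPST} shows that move equivalence of the associated plabic graphs implies topological equivalence. Recently, R.~Casals \cite{Cas26} proved that mutation equivalence implies topological equivalence for irreducible singularities with malleable divides.

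The Legendrian approach to these quivers originates in \cite{STWZ,Cas22}. Cluster structures on moduli of sheaves were constructed for positive braids in \cite{SW,GSW}, for complete grid plabic graphs by R.~Casals and D.~Weng \cite{CW}, and for braid varieties in \cite{CGGLSS}. These constructions read a diagram from left to right. A general divide has branches which turn back, and its conormal directions cover the whole circle, so it is not of this form. In addition, two morsifications come with no evident sequence of local moves between them. We deal with both issues on the Legendrian side, where there are more moves available than for divides.

\subsection{Main Results}
Section \ref{sec:divides} associates an oriented Legendrian link $\La(D)\subset(\mathbb{R}^3,\xi_{st})$ to a divide $D$. By the \emph{cluster variety} of a quiver we mean the spectrum of its cluster algebra with invertible principal coefficients.

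\begin{thm}[Main Result]\label{thm:main}
Let $D_1$ and $D_2$ be the divides of two real morsifications of real isolated plane curve singularities. The following are equivalent:
\begin{itemize}
\item[(i)] The two singularities have the same complex topological type.
\item[(ii)] The quivers $Q(D_1)$ and $Q(D_2)$ are mutation equivalent.
\item[(iii)] The links $\La(D_1)$ and $\La(D_2)$ are Legendrian isotopic.
\item[(iv)] The cluster varieties of $Q(D_1)$ and $Q(D_2)$ become isomorphic, as complex algebraic varieties, after multiplying them by algebraic tori.
\end{itemize}
\end{thm}

The equivalence of (i) and (ii) is the conjecture. The core of the article is the implication from (i) to (ii), which follows from the next result. We write $\La_\beta$ for the rainbow closure of a positive braid word $\beta$, $X(\beta)$ for its Bott--Samelson variety, and $Q(\beta)$ for the mutable part of the initial quiver of $X(\beta)$.

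\begin{thm}\label{thm:seed}
Let $D$ be a divide and $\beta$ a positive braid word in which every generator occurs. Suppose that $\La(D)$ is Legendrian isotopic to $\La_\beta$. Then the isotopy identifies the moduli space of framed sheaves on $\La(D)$ with $X(\beta)$, and $Q(D)$ is the mutable part of the quiver of a seed of $X(\beta)$.
\end{thm}

Section \ref{sec:links} shows that the hypothesis holds for every real morsification, with $\beta$ the braid of the singularity. Properties of $Q(\beta)$ which are invariant under mutation, such as those in \cite{SW,CGGLSS}, therefore pass to all morsifications.

\begin{cor}
The quiver of any real morsification is locally acyclic and admits a reddening sequence, and its cluster algebra equals its upper cluster algebra. For a singularity of the topological type of $x^a+y^b$, it has the cluster type of the Grassmannian $\operatorname{Gr}(a,a+b)$.
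\end{cor}

The last assertion holds because the quiver of $(\sigma_1\cdots\sigma_{a-1})^b$ is the rectangular quiver of the Grassmannian. The proof of Theorem \ref{thm:seed} follows this dictionary:

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Divide} & \textbf{Sheaves on a front} & \textbf{Cluster theory}\\
\hline
Weights on the corners & Open ruling stratum & Cluster torus\\
Node or region $f$ & Degeneration of sheaves & Divisor $\{A_k=0\}$\\
Monodromy around $f$ & Condition for the degeneration to exist & Exchange ratio $\hat y_k$\\
& Reidemeister move & At most one mutation\\
\hline
\end{tabular}
\end{center}

The mutations that arise need not be square moves. In particular, we do not prove the conjectures in \cite{FPST} on malleability or on move equivalence of plabic graphs.

\medskip
\noindent\textbf{Notation.} We write $[a,b]$ for an interval of integers. An \emph{open torus} in a variety is a Zariski open subset isomorphic to a power of $\C^\times$. Characters of a torus are identified with its units modulo constants.

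\section{Cluster Tori and Normal Rulings}\label{sec:rulings}

In this section we show that every generic front in the Legendrian isotopy class of $\La_\beta$ singles out a cluster torus in $X(\beta)$.

\subsection{Bott--Samelson varieties}\label{ssec:BS}
Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ be a positive word on $m$ strands in which every generator occurs, and set $\mu=\ell-m+1$. Let $B_i(z)$ be the $m\times m$ identity matrix with the block $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ inserted in rows and columns $i,i+1$. Let $\Delta_i$ be the leading principal minor of size $i$. Then
\[
X=X(\beta)=\{z\in\C^\ell:\ \Delta_i(B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell))\ne0\text{ for all }i\in[1,m-1]\}.
\]
We use the following known facts.
\begin{itemize}
\item[(C1)] The ring $\cO(X)$ is a cluster algebra with initial variables $A_k=\Delta_{i_k}(B_{i_1}(z_1)\cdots B_{i_k}(z_k))$, $k\in[1,\ell]$. The last variable of each level $i$ is frozen and inverted. The other $\mu$ are mutable, and $Q(\beta)$ is the quiver of the plabic fence of $\beta$. Braid relations preserve its mutation class \cite{SW,GSW,CGGLSS}.
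\item[(C2)] The exchange matrix has really full rank \cite{CGGLSS}. That is, if $A_kA_k'=M_k^++M_k^-$ are the exchange relations of a seed, the characters $\hat y_k=M_k^+/M_k^-$ are part of a basis of the character lattice.
\item[(C3)] The ring $\cO(X)$ is factorial, being a localized polynomial ring. Its units are the frozen monomials, and the mutable variables are pairwise non-associate primes \cite[Theorem 1.3]{GLS}.
\end{itemize}
Thus the complement of a cluster torus $U$ is the union of the $\mu$ prime divisors $H_k=\{A_k=0\}$. The mutated torus $U_k$ meets $H_k$ in a dense open set, and the variables other than $A_k$ map $H_k$ dominantly to the hypersurface $\{\hat y_k=-1\}$. The form $\Omega=\bigwedge_j\dlog A_j$ is regular on $U$ and on each $U_k$, and hence on $X$.

\begin{lemma}\label{lem:adjacent}
The complement of an open torus in $X$ is a union of exactly $\mu$ prime divisors. Suppose that the complements of two open tori $U$ and $U'$ share at least $\mu-1$ components. If $U$ is a cluster torus, then so is $U'$.
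\end{lemma}

\begin{proof}
The complement of an affine open set has pure codimension one. By factoriality, the equations of its components freely generate the units of the open set modulo those of $X$. Comparing ranks gives $\ell-(m-1)=\mu$ components. In particular, two nested open tori are equal.

Suppose that $U'\neq U$. Let $H_k$ be the component which meets $U'$, and let $g$ be an equation of the component of $X\setminus U'$ which meets $U$. Then $\cO(U')=S[g^{\pm1}]$, where $S$ is the Laurent polynomial ring in the variables $A_j$, $j\neq k$. Since $A_kA_k'\in S$, we have $A_k=sg^n$ and $A_k'=s'g^{-n}$ with $s,s'\in S$ and $ss'=M_k^++M_k^-$. This binomial is irreducible in $S$ by (C2). As $A_k$ is not a unit on $U'$, the element $s'$ is a unit. Hence $A_k'$ does not vanish on $U'$, so $U'\subset U_k$ and $U'=U_k$.
\end{proof}

\subsection{Moduli of sheaves}
We follow \cite{STZ}: fronts lie in the $(x,z)$-plane, singular supports point downwards, and maps between stalks point upwards. Let $\La$ be a Legendrian link with a $\Z$-valued Maslov potential, and let $T\subset\La$ be a finite set meeting every component.

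A \emph{family} over a smooth affine variety $\operatorname{Spec}R$ is a compactly supported constructible complex of $R$-modules with singular support in $\La$, whose microstalks are invertible modules in the degrees prescribed by the potential, together with a generator of the microstalk at each point of $T$. Let $\fM(\La,T)$ be the functor of isomorphism classes of families, as in \cite[Section 2.7]{CW}.
\begin{itemize}
\item[(S1)] A Legendrian isotopy, carrying along the potential and $T$, induces an isomorphism of these functors \cite{GKS}, \cite[Theorem 4.1]{STZ}. If the front only moves over an interval of the $x$-axis, the restriction of a sheaf to a vertical line outside this interval is unchanged.
\item[(S2)] Give $\La_\beta$ the potential $0$ on its $m$ lower strands and $1$ on its upper strands. Put one marked point on each lower strand, to the left of all crossings. Then $\fM(\La_\beta,T)$ is represented by $X(\beta)$. A point gives an upper flag and a sequence of lower flags, and it lies in the initial cluster torus if and only if every lower flag is opposite to the upper flag \cite{STZ,SW}, \cite[Section 4.1]{CW}.
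\end{itemize}

\subsection{Ruling strata}
The restriction of a sheaf over $\C$ to a generic vertical line is an acyclic complex filtered by the strands. It is a direct sum of shifted constant sheaves on half-open intervals, called \emph{bars}, whose endpoints pair up the strands \cite{Bar}.

A \emph{ruling}, which for us is always graded and normal, is a choice of such a pairing between any two consecutive singularities of the front, subject to two rules. A cusp creates or removes a bar. At a crossing, either the pairing follows the strands, or it stays the same as a pairing of positions. The second case is called a \emph{switch}. It is allowed only if the two strands have the same potential and their bars are nested or disjoint. Set
\[
\chi(\rho)=\#\{\text{left cusps}\}-\#\{\text{switches of }\rho\}.
\]
The number of rulings with a given value of $\chi$ is invariant under Legendrian isotopies which carry along the potential \cite{ChP}. The next lemma is well known, see \cite{HR} and \cite[Section 7]{NRSSZ}.

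\begin{lemma}\label{lem:local}
Consider a vertical strip containing one singularity of a front. Two pairings on its sides come from a sheaf on the strip if and only if they obey the rules above, and this sheaf is then unique up to isomorphism. Each of its indecomposable summands follows one bar, except that the two bars of a switch lie in one summand.
\end{lemma}

\begin{proof}
At a cusp, the new bar splits off. At a crossing of the strands $i$ and $i+1$, which cannot be paired with each other, choose a basis $e_1,e_2,\ldots$ of the filtered complex on the left in which the differential follows the bars. The sheaf amounts to a second filtration, in whose $i$th step $e_i$ is replaced by $e_{i+1}+ze_i$. Here $z=0$ if the two potentials differ, and for $z=0$ the pairing follows the strands.

Suppose that the potentials agree. If the two bars are interlaced, an automorphism of the filtered complex sends $e_{i+1}$ to $e_{i+1}+ze_i$, and we can take $z=0$. Otherwise, a nonzero $z$ can be rescaled to $1$, and it gives a switch.
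\end{proof}

Now let $(\La,T)$ be isotopic to $(\La_\beta,T)$, with their potentials, so that $\fM(\La,T)=X$. A generic front of $\La$ partitions $X$ into subsets $X_\rho$ indexed by its rulings. The following is a form of the decomposition of Henry and Rutherford \cite{HR}.

\begin{prop}\label{prop:strata}
Each $X_\rho$ is the image of an irreducible variety. If $\chi(\rho)=m-\ell$, then $X_\rho$ is an open torus.
\end{prop}

\begin{proof}
Cut the plane into strips with one singularity each, and take on each strip the sheaf given by Lemma \ref{lem:local}. Let $G_j$ be the automorphism group of the direct sum of bars on the $j$th cut. It is the group of units of a finite-dimensional algebra. The bars are pairwise non-isomorphic and have only scalar endomorphisms, so $G_j$ is an extension of $(\C^\times)^{\{\text{bars}\}}$ by a unipotent group. Gluing the strips and choosing framings gives a family over $G=\prod_jG_j\times(\C^\times)^T$. The resulting morphism $\phi:G\to X$ has image $X_\rho$.

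Let $\Gamma_\rho$ be the graph with a vertex for each indecomposable summand on each strip, an edge for each bar on each cut, and a leaf for each point of $T$. Its Euler characteristic is $\chi(\rho)$, and each of its components meets $T$. The diagonal part of $g\in G$ is a $1$-cochain on $\Gamma_\rho$. Let $c(g)$ be its class in the torus $U_\rho=H^1(\Gamma_\rho,T;\C^\times)$, which has dimension $m-\chi(\rho)$.

An automorphism of the sheaf on a strip acts by a single scalar on all microstalks of a given summand. Therefore $c(g)$ depends only on $\phi(g)$. As a variety $G\cong U_\rho\times N$, with $N$ irreducible and $c$ the first projection.

Suppose that $\chi(\rho)=m-\ell$. For each $n\in N$, the map $\phi(\cdot,n)$ is an injective morphism between smooth complex varieties of dimension $\ell$, and thus an open immersion. Fix $(u,n_0)$. For $n$ close to $n_0$, the point $\phi(u,n)$ lies in the open set $\phi(U_\rho,n_0)$, and so it equals $\phi(u,n_0)$. Hence $\phi$ does not depend on $n$, and $X_\rho\cong U_\rho$.
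\end{proof}

\subsection{Reidemeister moves}
The ruling of $\La_\beta$ with a switch at every crossing has $\chi=m-\ell$. Hence every generic front of $\La$ has such a ruling. It is unique, since two open tori in $X$ intersect. We call its stratum the \emph{ruling torus} of the front.

\begin{thm}\label{thm:ruling}
The ruling torus of every generic front of $\La$ is a cluster torus of $X(\beta)$.
\end{thm}

\begin{proof}
For the front of $\La_\beta$ this is (S2). Two generic fronts differ by planar isotopies preserving the order of the $x$-coordinates of the singularities, exchanges of two such coordinates, and Reidemeister moves. The first kind of move does not change the strata. Each of the other moves takes place in a vertical strip containing no further singularities.

We claim that, for one of the two fronts involved in a move, at most two rulings can agree outside the strip.
\begin{itemize}
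\item[-] For the first two Reidemeister moves, one of the fronts has no crossings in the strip.
\item[-] For an exchange there is one intermediate pairing, and at most two choices for it.
\item[-] For the third move, suppose first that two of the three strands are paired on the left. Their potentials differ, so at most one of the three crossings can be a switch. Otherwise, the pairings on the two sides determine the product in $S_3$ of the transpositions at the crossings which are not switches. At most two subwords of $s_1s_2s_1$ have the same product.
\end{itemize}

Let $U$ be the ruling torus of that front and $U'$ the ruling torus of the other. Since $U$ and $U'$ intersect, their rulings agree outside the strip by (S1). Thus $U'\setminus U$ is empty or lies in a single stratum $X_\rho$ of the first front. The closure of $X_\rho$ is irreducible and disjoint from $U$, so it contains at most one divisor. By Lemma \ref{lem:adjacent}, $U$ is a cluster torus if and only if $U'$ is.
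\end{proof}

\section{Divides, Their Fronts and Their Seeds}\label{sec:divides}

In this section we construct $\La(D)$, find the ruling torus of its front, and compute the seed of that torus. This proves Theorem \ref{thm:seed}.

\subsection{The quiver of a divide}
We use the definitions of \cite{FPST}. A divide $D$ is a connected union of generically immersed circles and intervals in a disk, with the endpoints on the boundary. Its \emph{nodes} are the double points, and its \emph{edges} are the components of $D$ minus the nodes. Its \emph{regions} are the complementary components which miss the boundary. These are disks, and the union of the closed regions and the nodes is required to be connected. The four angles at a node are its \emph{corners}.

Give the complementary components alternating signs. Each corner takes the sign of the component containing it. The vertices of $Q(D)$ are the nodes and the regions, and the arrows are as follows:
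\begin{itemize}
\item[-] an arrow $p\to g$ for each corner of a positive region $g$ at a node $p$;
\item[-] an arrow $h\to p$ for each corner of a negative region $h$ at a node $p$;
\item[-] an arrow $g\to h$ for each edge between a positive region $g$ and a negative region $h$.
\end{itemize}
This quiver is connected. If $D$ has $n$ nodes and $b$ intervals, then $Q(D)$ has $\mu(D)=2n-b+1$ vertices. For a real morsification, $\mu(D)$ is the Milnor number.

Mutating once at every node creates two arrows $h\to g$ for each edge between $g$ and $h$, one for each end of the edge. The result is the opposite quiver. Hence $Q(D)$ and its opposite are mutation equivalent, and the choice of signs is immaterial.

At each node, number the half-edges $1,2,3,4$ counterclockwise so that the corners $12$ and $34$ are positive. An edge with two ends at nodes is then odd at one end and even at the other.

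\subsection{The front of a divide}
Place $D$ generically in the strip $0<y<1$ of the $(x,y)$-plane, and let $\nu$ be its number of vertical tangencies. Thicken each branch to a thin closed immersed band. Let $C$ be the boundary of the bands, co-oriented towards their interior.

Near each node the bands overlap in a quadrilateral, with a top, a bottom, a left and a right vertex. By adjusting the widths of the bands, we arrange that the vertical lines between the top and bottom vertices cross the two sides to which the odd half-edges are attached.

The curve $C$ has two vertical tangencies for each one of $D$, an \emph{outer} one and an \emph{inner} one, and it has an outer one at each end of an interval. We assume that their $x$-coordinates are distinct and avoid the quadrilaterals. They cut $C$ into \emph{ceilings}, which have the band below them, and \emph{floors}.

\begin{definition}\label{def:front}
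Draw each ceiling in the $(x,z)$-plane with $z=y$, and each floor with $z=2-y$. For each vertical tangency $(x_0,y_0)$ of $C$, add the \emph{wall} joining $(x_0,y_0)$ to $(x_0,2-y_0)$. Tilt the wall slightly, so that its slope has the same sign as the slope of the adjacent ceiling. It then meets one of the two adjacent arcs in a cusp and continues into the other. After smoothing, this is the front of a Legendrian link $\La(D)$.
\end{definition}

Give the ceilings potential $0$ and the floors potential $1$, and orient them rightwards and leftwards respectively. For a divide with no vertical tangencies, Definition \ref{def:front} is a version of the front of a plabic fence in \cite[Section 2.4]{CW}. The underlying unfolding of $D$ goes back to \cite{CP,Hir}.

\begin{lemma}\label{lem:tb}
The link $\La(D)$ is smoothly isotopic to A'Campo's link of $D$, and $\tb(\La(D))=\mu(D)-1$.
\end{lemma}

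\begin{proof}
View $S^3$ as the circle bundle of directions over the disk, with the circles over the boundary collapsed. A'Campo's link is the set of directions tangent to $D$, and it is isotopic to the conormal lift of $C$.

Realize this open book with binding the line $z=1$, so that the lower and upper halves of the $(x,z)$-plane are the pages of downward and upward covectors. Deform the lift so that it stays near these two pages, except at the vertical tangencies, where it turns through half of the book. Its projection is the curve of Definition \ref{def:front}. The depth of a strand is monotone in the $dx$-component of its covector. Hence crossings are ordered by slope, with the walls having slope $\pm\infty$, as in a front. The orientation convention for $S^3$ does not depend on $D$, and it is the correct one because a single node gives the positive Hopf link.

Each node gives two positive crossings. A wall crosses the ceiling and the floor of each band above its tangency, with opposite signs. Each inner wall has one further crossing, with the outer ceiling of its own band, and this crossing is positive. There are $\nu+b$ left cusps and as many right cusps. Thus $\tb=(2n+\nu)-(\nu+b)=\mu(D)-1$.
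\end{proof}

\subsection{Sheaves from linear data}
Let $R$ be the coordinate ring of a smooth irreducible affine variety. Place the marked points $T$ on the parts of $C$ which run along edges of $D$.

\begin{definition}
A \emph{linear datum} over $R$ consists of:
\begin{itemize}
\item[-] a nonzero element $a_g\in R$ for each complementary component $g$, with $a_g=1$ unless $g$ is a region;
\item[-] a surjection $\pi_{e,g}:R\to R/a_g$ for each edge $e$ and each component $g$ adjacent to it;
\item[-] for each node $p$, a module $P_p\cong R^2$ with four surjective linear forms $\la_1,\ldots,\la_4$.
\end{itemize}
For each corner in $g$, between half-edges $i,j$ of edges $e,e'$, we require the exactness of
\begin{equation}\label{eq:corner}
0\longrightarrow P_p\xrightarrow{(\la_i,\la_j)}R\oplus R\xrightarrow{\pi_{e,g}-\pi_{e',g}}R/a_g\longrightarrow0.
\end{equation}
\end{definition}

A linear datum defines a sheaf $\cF$ on the $(x,y)$-plane. Its stalk is $P_p$ on the closed quadrilateral at $p$, it is $R$ on the rest of the closed bands, and it is $R/a_g$ on what remains of $g$. The generization maps are the $\la_i$ and the $\pi_{e,g}$. By \eqref{eq:corner}, the singular support of $\cF$ lies in the conormal lift of $C$. Its microstalks are the kernels of these maps, which are free of rank one.

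\begin{lemma}\label{lem:transform}
A linear datum and an element $t\in(R^\times)^T$ define a family in $\fM(\La(D),T)$.
\end{lemma}

\begin{proof}
Pull $\cF$ back to $(x,y,z)$-space, tensor it with the constant sheaf on the locally closed set $\{y<z,\ y\le2-z\}$, and push forward with compact supports to the $(x,z)$-plane. The result $\cG$ has stalks
\[
\cG_{(x,z)}=R\Gamma_c\big(\{x\}\times\{y<z,\ y\le 2-z\},\cF\big).
\]
We bound its singular support by \cite[Propositions 5.4.4, 5.4.5 and 5.4.14]{KS}. The face $y=z$ turns a covector $\xi\,dx+\eta\,dy$ of $\cF$ with $\eta<0$ into $\xi\,dx+\eta\,dz$ at $z=y$. The face $y=2-z$ turns one with $\eta>0$ into $\xi\,dx-\eta\,dz$ at $z=2-y$. A covector with $\eta=0$ contributes $\xi\,dx$ along a wall. There are no other contributions.

Thus the singular support of $\cG$ lies in the conormal lift of the untilted curve of Definition \ref{def:front}. The co-orientation of each wall becomes the downward one after tilting. The singular support condition is combinatorial \cite[Section 3.3]{STZ}: the stalk on the curve agrees with the stalk on the side to which it is co-oriented, and the squares at the crossings are exact. It is therefore preserved by a homeomorphism which tilts the walls and smooths the front.

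As $z$ increases, the stalk of $\cG$ gains the microstalk of $\cF$ at each ceiling and loses it at each floor. So the microstalks of $\cG$ are those of $\cF$, in the prescribed degrees. At a marked point $s$ between an edge and a component $g$, the microstalk is $a_gR$, and we frame it by $t_sa_g$.
\end{proof}

\subsection{The torus of a divide}
Assign a weight $w_c\in\C^\times$ to each corner $c$. Define a linear datum with all $a_g=1$ by taking $\la_1,\la_3$ as coordinates on $P_p$ and setting
\begin{equation}\label{eq:weights}
\la_2=w_{12}\la_1+w_{23}\la_3,\qquad \la_4=w_{41}\la_1+w_{34}\la_3.
\end{equation}
The determinant of the two forms at a corner is, up to sign, the weight of the other corner at the same even half-edge. In particular, \eqref{eq:corner} is exact.

\begin{lemma}\label{lem:divideruling}
The ruling $\rho_D$ of the resulting sheaf $\cG$ does not depend on the weights, and $\chi(\rho_D)=1-\mu(D)$.
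\end{lemma}

\begin{proof}
On a vertical line which misses the walls, $\cG$ is the space of sections of $\cF$ on that line, with the flags of sections supported below and above a given height. These flags are opposite. This is clear away from the quadrilaterals. A line through a quadrilateral crosses either two consecutive sides or the two odd sides, and the corresponding forms are independent. Hence the bars are nested on all these lines, and both crossings of each node are switches.

Near a wall, $\cG$ is the direct sum of the sheaves given by the separate bands. So a crossing between different bands is not a switch. The remaining crossing of an inner wall is a switch. Indeed, the bar at the cusp joins the inner ceiling to the inner floor, whereas past the crossing each of these is joined to an outer arc. Thus $\chi(\rho_D)=(\nu+b)-(2n+\nu)$.
\end{proof}

For the rest of this section, fix a Legendrian isotopy from $\La(D)$ to $\La_\beta$ as in Theorem \ref{thm:seed}. Comparing Thurston--Bennequin invariants gives $\mu(D)=\ell-m+1=\mu$.

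The isotopy carries the potential of $\La(D)$ to a potential on $\La_\beta$ which admits a ruling with $\chi=m-\ell$. Such a ruling has a switch at each of the $\ell$ crossings. Since every generator occurs in $\beta$, the potential is the one in (S2) up to an overall shift. Transporting the marked points of (S2), we obtain
\[
\fM(\La(D),T)\cong X(\beta).
\]
If $\mu=1$, both $Q(D)$ and $Q(\beta)$ have a single vertex and we are done. We assume from now on that $\mu\geq2$.

Let $\Gamma$ be the graph with a vertex for each edge of $D$, an arrow for each corner, directed from its odd to its even half-edge, and a leaf for each marked point. The pairs $(w,t)$ are the $1$-cochains of $\Gamma$. The torus
\[
U_D=H^1(\Gamma,T;\C^\times)
\]
has dimension $\mu+m-1=\ell$. It plays the role of the torus of local systems on a conjugate surface in \cite{STWZ}.

\begin{prop}\label{prop:UD}
The sheaves given by \eqref{eq:weights} identify $U_D$ with a cluster torus of $X(\beta)$.
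\end{prop}

\begin{proof}
Rescaling the stalks of $\cF$ on the edges changes $(w,t)$ by a coboundary, so we obtain a morphism $U_D\to X$. We claim that it is injective. On a vertical line away from the walls and quadrilaterals, the stalks of $\cF$ on the edges are the lines determined by the two opposite flags. The map across an inner wall identifies the two lines of an edge which turns back. The passage across a node gives the linear relations among $\la_1,\ldots,\la_4$. Hence an isomorphism between two of the framed sheaves $\cG$ changes $(w,t)$ by a coboundary.

Thus $U_D\to X$ is an open immersion. By Lemma \ref{lem:divideruling}, its image lies in the ruling torus, and nested open tori are equal. Theorem \ref{thm:ruling} concludes the proof.
\end{proof}

\subsection{Degenerations at nodes and regions}
The graph $\Gamma$ is planar, and its bounded faces correspond to the vertices of $Q(D)$. Their monodromies are the independent characters
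\[
y_g=\prod_{c\subset g}w_c^{\sgn(g)}\quad\text{for a region }g,\qquad\qquad y_p=\frac{w_{23}w_{41}}{w_{12}w_{34}}\quad\text{for a node }p.
\]
We also attach to each vertex $f$ of $Q(D)$ an integer-valued function $v_f$ on the corners. For a node $p$, let $v_p$ be $-1$ on the four corners at $p$ and $0$ elsewhere. For a region $g$, let $v_g(c)=1$ if the other corner at the even half-edge of $c$ lies in $g$, and $v_g(c)=0$ otherwise.

Write $\langle v_f,y_{f'}\rangle$ for the exponent of $a$ in $y_{f'}$ after the substitution $w_c=a^{v_f(c)}$. If a region $g$ has $k$ corners at $p$, then
\[
\langle v_g,y_p\rangle=k\sgn(g)=-\langle v_p,y_g\rangle.
\]
If two regions $g,h$ share $k$ edges, then $\langle v_g,y_h\rangle=k\sgn(h)$. All other pairings vanish. In summary,
\begin{equation}\label{eq:pairing}
\langle v_f,y_{f'}\rangle=\#\{f'\to f\}-\#\{f\to f'\}\qquad\text{in }Q(D).
\end{equation}

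Let $\mathbb{T}$ be the torus of cochains $(w',t)$. For each vertex $f$, consider the smooth variety
\[
Y_f=\{(w',t,a,a')\in\mathbb{T}\times\C^2:\ y_f(w')=1+aa'\}.
\]

\begin{lemma}\label{lem:degenerate}
On $\{a\ne0\}\subset Y_f$, consider the linear datum \eqref{eq:weights} with weights $w_c=a^{v_f(c)}w'_c$. It extends to a linear datum over $Y_f$.
\end{lemma}

\begin{proof}
Let $f$ be a region. Keep the formulas \eqref{eq:weights}, and set $a_f=a$ and $a_g=1$ for $g\neq f$. The determinant at a corner outside $f$ is a unit, so \eqref{eq:corner} is exact there. At a corner $c$ of $f$, with odd half-edge $i$ and even half-edge $j$, the image of $(\la_i,\la_j)$ is
\[
\{(s,s')\in R^2:\ s'\equiv w_c's\bmod a\}.
\]
The corners of $f$ form a directed cycle in $\Gamma$. Hence compatible maps $\pi_{e,f}$ exist as soon as $\prod_{c\subset f}w'_c\equiv1$ modulo $a$, and this holds on $Y_f$.

Let $f$ be a node. Set all $a_g=1$, and take $\la_1,\la_2$ as coordinates on $P_f$. Using $y_f(w')=1+aa'$, the relations \eqref{eq:weights} at $f$ become
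\[
\la_3=\frac{1}{w_{23}'}\,(a\la_2-w_{12}'\la_1),\qquad \la_4=\frac{w'_{34}}{w'_{23}}\,(a'w_{12}'\la_1+\la_2).
\]
These forms are regular on $Y_f$. Up to units, the four determinants at the corners are $1$, $1$, $1+aa'$ and $1$, and $1+aa'=y_f(w')$ is a unit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:seed}}
Let $A_1,\ldots,A_\ell$ be the cluster of $U_D$. By Lemmas \ref{lem:transform} and \ref{lem:degenerate}, each vertex $f$ gives a morphism $\phi_f:Y_f\to X$. On $\{a\neq0\}$ it takes values in $U_D$, and a character $\chi$ of $U_D$ pulls back to $\chi(w',t)\,a^{\langle\tilde v_f,\chi\rangle}$. Here $\tilde v_f$ is the cocharacter of $U_D$ given by $v_f$ and by the powers of $a$ in the framings.

We have $\langle\tilde v_f,y_{f'}\rangle=\langle v_f,y_{f'}\rangle$. Since $Q(D)$ is connected, \eqref{eq:pairing} shows that $\tilde v_f\ne0$. Thus $\phi_f$ maps the divisor
\[
Z=\{a=0\}\cong\{y_f=1\}\times\C
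\]
into $X\setminus U_D$. This divisor is irreducible because $y_f$ is a primitive character of $\mathbb{T}$.

We claim that $\phi_f$ is a submersion along $Z$. Choose a rational basis $\chi_1,\ y_f,\ \chi_3,\ldots,\chi_\ell$ of the characters of $U_D$ on which $\tilde v_f$ takes the values $1,0,\ldots,0$. Set $\theta_j=\dlog\chi_j(w',t)$. Up to a nonzero constant,
\[
\phi_f^*\Omega=\Big(\frac{da}{a}+\theta_1\Big)\wedge\frac{a\,da'+a'\,da}{1+aa'}\wedge\theta_3\wedge\cdots\wedge\theta_\ell .
\]
At $a=0$ this equals $da\wedge(da'-a'\theta_1)\wedge\theta_3\wedge\cdots\wedge\theta_\ell$. It does not vanish, because $\theta_3,\ldots,\theta_\ell$ remain independent on $\{y_f=1\}$. Since $\Omega$ is regular on $X$, the claim follows.

Consequently $Z$ dominates one divisor $H_k$, with $k=k(f)$, and $\phi_f^*A_j$ vanishes along $Z$ to order $\delta_{jk}$. That is, $\langle\tilde v_f,A_j\rangle=\delta_{j,k(f)}$.

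The function $\hat y_k$ equals $-1$ on $H_k$, so the corresponding character is constant on $\{y_f=1\}\subset\mathbb{T}$. It is therefore a power of $y_f$. By (C2) it is primitive, and so $\hat y_{k(f)}=y_f^{\epsilon_f}$ as characters, with $\epsilon_f=\pm1$. The $y_f$ are independent, so $f\mapsto k(f)$ is injective. Both sets have $\mu$ elements, so it is a bijection onto the mutable vertices.

The entries of the exchange matrix are the exponents of $A_{k(f)}$ in $\hat y_{k(f')}$, which we have found to be $\epsilon_{f'}\langle v_f,y_{f'}\rangle$. Both the exchange matrix and \eqref{eq:pairing} are skew-symmetric, and $Q(D)$ is connected. Hence all the $\epsilon_f$ are equal, and the mutable part of the seed is $Q(D)$ or its opposite. In the second case, mutating at all the nodes gives $Q(D)$. \qed

\section{The Legendrian Link of a Singularity}\label{sec:links}

In this section we verify the hypothesis of Theorem \ref{thm:seed} for every real morsification.

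\subsection{The braid of a singularity}\label{ssec:braid}
Consider a singularity of multiplicity $m$, with link $K$ and Milnor number $\mu$. Choose coordinates in which $x=0$ is tangent to no branch. The roots $y_j(x)$ over a small circle form an $m$-stranded braid with closure $K$. The differences of the functions $y_j/x$ have leading terms $cx^\theta$ with $\theta\ge0$. Hence this braid is given by a positive word $\beta$ which starts with the full twist $(\sigma_1\cdots\sigma_{m-1})^m$.

The fiber surface of the closure of $\beta$ has first Betti number $\ell-m+1$. This number is therefore $\mu$, and $\tb(\La_\beta)=\mu-1$.

For a set $I$ of branches, deleting the other strands gives the braid $\beta_I$ of their union. It also contains a full twist. The fence of a full twist links every two adjacent levels, so by (C1) the quiver $Q(\beta_I)$ is connected or empty.

\begin{thm}\label{thm:unique}
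Any two oriented Legendrian links in the smooth isotopy class of $K$ with $\tb=\mu-1$ are Legendrian isotopic.
\end{thm}

This statement appears in \cite[Proposition 2.2]{Cas22}, where it is deduced from the classification of iterated torus knots in \cite{LaF}. Torus links and Seifert links are treated in \cite{DET,FM}. We need arbitrary configurations of branches, and so we give a proof. It uses convex surfaces \cite{Gir,Hon} in the manner of \cite{EH}.

We use the following facts about a tight solid torus with convex boundary \cite{Hon,EH}. Suppose that the dividing set is parallel to $b\,\mathsf{l}+a\,\mathsf{m}$, with $\mathsf{l}$ a longitude and $\mathsf{m}$ the meridian. Then $b\ne0$, and every slope smaller than $a/b$ is the dividing slope of a convex torus parallel to the boundary. There is a Legendrian core with twisting $\lfloor a/b\rfloor$ relative to $\mathsf{l}$. Finally, if there are two dividing curves and they are longitudes, the boundary data determine the tight structure.

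\subsection{Convex tori in the plumbing}
An embedded resolution decomposes the exterior of $K$ along tori into circle bundles $M_E$, one for each exceptional curve $E$, arranged in a tree. Let $E_1,\ldots,E_k$ be the other components of the total transform which meet $E$, and let $S_1,\ldots,S_k$ be the corresponding boundary tori of $M_E$.

Let $F$ be the fiber of $M_E$, and let $G_j\subset S_j$ be the meridian of $E_j$. Thus $G_j$ is a fiber of $M_{E_j}$, or a meridian of $K$ when $E_j$ is a strict transform. With $e=-E^2$, we have $\sum_jG_j=eF$ in $H_1(M_E)$.

Let $\alpha\geq2$ be the log discrepancy of $E$, and let $\alpha_j$ be that of $E_j$, with $\alpha_j=1$ for a strict transform. The adjunction formula gives
\begin{equation}\label{eq:adjunction}
\textstyle\sum_j\alpha_j=e\alpha+k-2.
\end{equation}

A fiber of $M_E$ is the link of a curvette of $E$. If $m_i$ are the multiplicities of this curvette at the blown-up points, then $\alpha=1+\sum m_i$. Its Milnor number is $\sum m_i(m_i-1)$, and the framing given by the fibration is $\sum m_i^2$. Bennequin's inequality then reads:
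\begin{equation}\label{eq:bennequin}
\text{a Legendrian knot isotopic to }F\text{ has twisting at most }-\alpha\text{ relative to the fibration.}
\end{equation}

Let $\La$ be as in Theorem \ref{thm:unique}. Both $\tb$ and $\mu-1$ are the sum of their values on the components plus twice the linking numbers. So every component of $\La$ attains the bound \eqref{eq:bennequin}.

We call $S_j$ \emph{standard} if it is convex and its coherently oriented dividing set has class $\pm2(\alpha G_j-\alpha_jF)$. This condition is symmetric in the two sides of $S_j$. The boundaries of standard neighborhoods of the components of $\La$ are standard.

\begin{lemma}\label{lem:propagate}
Suppose that $S_1$ is standard. Then the other boundary tori of $M_E$ can be made standard by an isotopy in the exterior of $\La$ and on the same side of $S_1$ as $M_E$. Moreover, there are disjoint convex vertical annuli from $S_1$ to $S_2,\ldots,S_k$ whose dividing arcs all run across. They cut $M_E$ into a solid torus $W$ with two longitudinal dividing curves.
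\end{lemma}

\begin{proof}
The ruling curves of $S_1$ in the class $F$ have twisting $-\alpha$. Take disjoint parallel copies of one of them in an invariant neighborhood of $S_1$. Isotope each $S_j$ which is not yet standard so that it contains one copy, and make it convex. By \eqref{eq:bennequin}, its dividing set has geometric intersection number exactly $2\alpha$ with $F$. So the dividing set of every $S_j$ has class $2(\alpha G_j-c_jF)$ for some $c_j\in\Z$.

We claim that $c_j\ge\alpha_j$. This is clear if $E_j$ is a strict transform. Otherwise, \eqref{eq:bennequin} for $E_j$ gives $|c_j|\geq\alpha_j$. The torus $S_j$ bounds a solid torus $V\subset S^3$. A fiber of the adjacent piece outside $V$ has positive linking number with both $F$ and $G_j$, so the meridian of $V$ is $pG_j-qF$ with $pq>0$. If $c_j<0$, the slopes of $F$ and $G_j$ separate this meridian from the dividing slope. Then $V$ contains a convex torus with dividing slope $F$ or $G_j$. Its Legendrian divides have twisting $0$, contradicting \eqref{eq:bennequin}. This proves the claim.

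Join ruling curves of $S_1$ to ruling curves of $S_2,\ldots,S_k$ by disjoint convex vertical annuli. A boundary-parallel dividing arc would give a bypass, and hence a fiber with twisting $1-\alpha$. So all the dividing arcs run across.

Cut along the annuli and round the edges. The resulting solid torus $W$ has meridian $\mathsf{m}=eF-\sum G_j$, and its dividing set has class $2(bF-\alpha\mathsf{m})$, where
\[
\textstyle b=e\alpha-\sum_jc_j+(k-1)\varepsilon .
\]
Here $\varepsilon$ is the universal contribution of one annulus in the edge-rounding lemma \cite[Lemma 3.11]{Hon}.

If $b<0$ or $b\geq2$, then $\lfloor-\alpha/b\rfloor>-\alpha$, contradicting \eqref{eq:bennequin}. Hence $b=1$, and there are two longitudinal dividing curves. The same argument applies to an invariant neighborhood of $S_1$, for which $b=\varepsilon$, and so $\varepsilon=1$. Now \eqref{eq:adjunction} gives $\sum c_j=\sum\alpha_j$. Therefore $c_j=\alpha_j$ for all $j$.
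\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}
Let $\La$ and $\La'$ be two such links, and let $h$ be a diffeomorphism of $S^3$, isotopic to the identity, with $h(\La)=\La'$. Start from one component and move outwards through the tree. By Lemma \ref{lem:propagate}, we can make all the tori standard for both links. We can also assume that $h$ matches the two decompositions, and that it is a co-orientation preserving contactomorphism on the neighborhood of the first component.

We now isotope $h$ to a contactomorphism one piece at a time, in the same order. Suppose that $h$ is contact on the pieces treated so far, and let $S_1$ be the torus through which we enter $M_E$. Choose the annuli for $\La'$ isotopic to the images of those for $\La$, and starting at the images of their boundary curves on $S_1$.

The dividing arcs on each annulus run across. By sliding the far end of the annulus and the torus $S_j$ along the fibers, we can make $h$ match them. Cut along its ruling curve, $S_j$ becomes an annulus on which both dividing sets run across. They have the same homology class in $S_j$, so they can be matched relative to this curve. By Giroux flexibility, $h$ can then be made contact near the tori and the annuli. By uniqueness of the tight structure on $W$, it can be made contact on all of $M_E$.

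It remains to treat the neighborhoods of the other components. On the boundary of such a neighborhood, $h$ differs from the standard identification by a diffeomorphism which is isotopic to the identity and preserves the two dividing curves and the signs of their complement. Such a diffeomorphism is isotopic to the identity through maps of the same kind. Hence $h$ extends as a contactomorphism taking core to core.

We obtain a co-orientation preserving contactomorphism of $S^3$ taking $\La$ to $\La'$. The group of these is connected \cite{El}, so $\La$ and $\La'$ are Legendrian isotopic. \qed

\medskip
For the divide of a real morsification, A'Campo's link is the link of the singularity; see \cite{AC} and \cite[Section 7]{FPST}. Combining Lemma \ref{lem:tb}, Theorem \ref{thm:unique} and Theorem \ref{thm:seed}, we obtain the following.

\begin{cor}\label{cor:forward}
Let $D$ be the divide of a real morsification, and let $\beta$ be the braid of any singularity of the same complex topological type. Then $\La(D)$ is Legendrian isotopic to $\La_\beta$, and $Q(D)$ is mutation equivalent to $Q(\beta)$.
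\end{cor}

\section{Recovering the Singularity from Its Cluster Variety}\label{sec:torelli}

The topological type of a singularity is determined by the characteristic exponents of its branches and by their pairwise intersection numbers \cite{Wall}. In this section we read this data from the variety $X(\beta)$, and then conclude the proof of Theorem \ref{thm:main}.

\begin{thm}\label{thm:torelli}
Let $\beta$ and $\beta'$ be the braids of two singularities. If $X(\beta)\times(\C^\times)^a\cong X(\beta')\times(\C^\times)^{a'}$ as complex varieties, then the singularities have the same topological type.
\end{thm}

\subsection{Point counts of a branch}
Set $u=1/q$. Let $\chi_\la$ be the irreducible characters of the Hecke algebra of $S_m$, normalized so that the generators have eigenvalues $1$ and $-u$, and so that $\chi_{(m)}$ sends them to $1$. Define
\[
\operatorname{ch}(\beta)=\sum_\la\chi_\la(\beta)s_\la,\qquad \operatorname{ev}(s_\la)=s_\la(1,u,u^2,\ldots).
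\]
In the usual normalization of the Hecke algebra, counting chains of flags shows that $q^{\binom m2}\#X(\beta)(\mathbb{F}_q)$ is the canonical trace of the product of $\beta$ and the full twist. Expanding this trace in irreducible characters \cite[Chapter 9]{GP} gives
\begin{equation}\label{eq:count}
Z_\beta(u):=\frac{u^\ell\,\#X(\beta)(\mathbb{F}_q)}{(1-u)^m}=\operatorname{ev}(\operatorname{ch}(\beta)).
\end{equation}

\begin{prop}\label{prop:branch}
If $\beta$ is the braid of a branch, then $Z_\beta$ determines its characteristic exponents.
\end{prop}

\begin{proof}
Let $\theta_i=q_i/p_i$, $i\in[1,g]$, be the Newton pairs in lowest terms. Thus $p_i\ge2$, $m=p_1\cdots p_g$, $\theta_1>1$ and $\theta_i>0$. Let $\psi_p$ be the Adams operation on symmetric functions, and set
\[
\kappa(\la)=\binom{|\la|}{2}-\sum_{(i,j)\in\la}(j-i)\ \geq0,\qquad \tau^\theta s_\la=u^{\theta\kappa(\la)}s_\la .
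\]
The cabling formula \cite{RJ,MM}, applied to the iterated cable $\beta$ as in \cite{Mau}, gives
\[
\operatorname{ch}(\beta)=\tau^{\theta_1}\psi_{p_1}\cdots\tau^{\theta_g}\psi_{p_g}(s_{(1)}).
\]
The power of $u$ depending on framings is fixed by the coefficient of $s_{(m)}$, which is $1$ on both sides.

For $i<g$, let $d=p_{i+1}\cdots p_g$ and write $Z_\beta=\mathsf{E}_i(\mathsf{G}_i)$, where
\[
\mathsf{E}_i=\operatorname{ev}\circ\tau^{\theta_1}\psi_{p_1}\cdots\tau^{\theta_i}\psi_{p_i},\qquad \mathsf{G}_i=\tau^{\theta_{i+1}}\psi_{p_{i+1}}\cdots\tau^{\theta_g}\psi_{p_g}(s_{(1)}).
\]
Let $o_i(\la)$ be the order in $u$ of $\mathsf{E}_i(s_\la)$. Both $o_0(\la)=\sum(j-1)\la_j$ and $\kappa(\la)$ are strictly decreasing for the dominance order. Also, $\psi_ps_\la$ is $s_{p\la}$ plus terms lower in this order. By induction,
\[
o_i(\la)=o_{i-1}(p_i\la)+\theta_i\kappa(p_i\la),
\]
and $o_i$ is finite and strictly decreasing.

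Let $p=p_{i+1}$. Among the $\psi_ps_\la$ of degree $d$, only $\psi_ps_{(d/p)}$ involves $s_{(d)}$ or $s_{(d-1,1)}$, and its coefficients on these are $1$ and $-1$. Since $\kappa(d-1,1)=d$, we get
\[
\mathsf{G}_i=s_{(d)}-u^{\theta_{i+1}d}s_{(d-1,1)}+\sum_{\la<(d-1,1)}c_\la s_\la,
\]
where each $c_\la$ has order greater than $\theta_{i+1}d$. Therefore
\begin{equation}\label{eq:order}
\operatorname{ord}\big(Z_\beta-\mathsf{E}_i(s_{(d)})\big)=o_i(d-1,1)+\theta_{i+1}d.
\end{equation}
For $i=0$ the right side is $1+\theta_1m>m+1$, and $\mathsf{E}_0(s_{(m)})=\prod_{k\le m}(1-u^k)^{-1}$. Hence
\[
Z_\beta\prod_{k\geq1}(1-u^k)=1-u^{m+1}+\cdots.
\]
This also holds for a smooth branch, and it determines $m$. Given $m$ and $\theta_1,\ldots,\theta_i$, we know $d$ and $\mathsf{E}_i$. If $d>1$, then \eqref{eq:order} determines $\theta_{i+1}$.
\end{proof}

\subsection{Logarithmic forms and symmetries}
For a smooth variety $Y$, let $\cL(Y)$ be the space of regular $2$-forms with logarithmic poles on a normal crossing compactification. It does not depend on the compactification. If $Y$ contains an open torus, then $\cL(Y)$ consists of the translation invariant forms on the torus which extend to $Y$.

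Let $e_k=A_k\partial/\partial A_k$. By skew-symmetry of the exchange matrix, there is an invariant form $\omega_\beta$ on the initial torus of $X(\beta)$ with $\iota_{e_k}\omega_\beta=\dlog\hat y_k$ for all mutable $k$. We take $\omega_\beta=0$ if there are no mutable vertices. The next lemma is a case of the results in \cite{LS}.

\begin{lemma}\label{lem:forms}
Let $Y$ be a product of a torus and varieties $X(\beta_I)$ as in Subsection \ref{ssec:braid}. Then $\cL(Y)$ is spanned by the forms $\omega_{\beta_I}$ and the forms $\dlog f\wedge\dlog f'$, with $f,f'$ units on $Y$.
\end{lemma}

\begin{proof}
An invariant form $\omega$ is regular along $H_k$ if and only if its residue $\iota_{e_k}\omega$ vanishes on $\{\hat y_k=-1\}$. This means that $\iota_{e_k}\omega=c_k\dlog\hat y_k$ for a constant $c_k$. Skew-symmetry gives $c_j=c_k$ for adjacent vertices, and each $Q(\beta_I)$ is connected. After subtracting multiples of the $\omega_{\beta_I}$, only units are involved.
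\end{proof}

The diagonal torus of $\operatorname{PGL}_m$ acts on $X(\beta)$ through the identity
\[
t\,B_i(z)=B_i(t_it_{i+1}^{-1}z)\,s_i(t).
\]
Thus $z_k$ is scaled by the ratio of the entries attached to the two strands at the $k$th crossing. The action is faithful and the $A_k$ are homogeneous. It preserves each $H_k$, and so it fixes each $\hat y_k$. If $w$ is the permutation of $\beta$, the frozen variables are scaled by the leading principal minors of $t/w(t)$.

Suppose that the singularity has $r$ branches. Let $\fh\cong\C^r/\C$ be the Lie algebra of the subtorus where $t$ is constant on each branch. We view it as a space of vector fields on $Y=X(\beta)\times(\C^\times)^a$.

\begin{lemma}\label{lem:h}
A vector field $\xi$ on $Y$ lies in $\fh$ if and only if it kills all units and, for every $\omega\in\cL(Y)$, the form $\iota_\xi\omega$ is a constant linear combination of logarithmic differentials of units. If $\xi\in\fh$ is nonzero, then $\iota_\xi\omega_\beta\ne0$.
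\end{lemma}

\begin{proof}
A field which kills the units has the form $\xi=\sum\xi_ke_k$, summed over the mutable $k$, and then $\iota_\xi\omega_\beta=\sum\xi_k\dlog\hat y_k$. By (C2), this is nonzero if $\xi\neq0$. By Lemma \ref{lem:forms}, the stated condition holds if and only if the $\xi_k$ are constant and lie in the kernel of the mutable exchange matrix. By skew-symmetry, this says that $\xi$ is invariant and kills every $\hat y_k$.

The invariant fields on the initial torus of $X(\beta)$ which kill every $\hat y_k$ form a space of dimension $m-1$. This space is therefore the Lie algebra of the diagonal torus. Those which also kill the frozen variables are those fixed by $w$, and they form $\fh$.
\end{proof}

An element $\xi\in\fh$ partitions the branches into the sets $I$ on which it is constant. It vanishes where $z_k=0$ for all crossings between different sets. At such a point, the product of the $B_{i_k}(z_k)$ is, up to signs, a block matrix whose blocks are the products for the braids $\beta_I$. Its leading principal minors are products of those of the blocks, and every leading principal minor of every block occurs. Hence
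\begin{equation}\label{eq:fixed}
\{\xi=0\}\cong\prod_IX(\beta_I)\times(\C^\times)^a.
\end{equation}
These fixed loci are also studied in \cite{CGSS}.

\subsection{Proof of Theorem \ref{thm:torelli}}
By Lemma \ref{lem:h}, the isomorphism identifies $\fh$ with $\fh'$. In particular, both singularities have the same number $r$ of branches. The common zero locus $Y^\fh$ is the product of the $X(\beta_i)$ and a torus.

\smallskip\noindent\emph{Intersection numbers.}
The nonzero weights of $\fh$ on the tangent space at a point of $Y^\fh$ are the roots $\pm(\xi_i-\xi_j)$. The total multiplicity of such a pair is the number of crossings between the branches $i$ and $j$. This is twice their intersection number, which is positive. An isomorphism of root systems of type $A_{r-1}$ is a permutation up to sign. We obtain a bijection $\pi$ between the branches which preserves the intersection numbers.

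\smallskip\noindent\emph{Branches.}
For one branch $w$ is an $m_i$-cycle, so $t\mapsto t/w(t)$ is an isomorphism from the diagonal torus of $\operatorname{PGL}_{m_i}$ to that of $\operatorname{SL}_{m_i}$. Thus
\[
X(\beta_i)\cong Y_i\times(\C^\times)^{m_i-1},
\]
where $Y_i$ is any fiber of the frozen variables. It is a point exactly when the branch is smooth. By the proof of Lemma \ref{lem:h} with $r=1$, the mutable exchange matrix of $\beta_i$ is invertible. So the restriction $\omega_i$ of $\omega_{\beta_i}$ to $Y_i$ is generically nondegenerate.

The fibers of the units on $Y^\fh$ are the products $P=\prod Y_i$, and the isomorphism maps $P$ to such a fiber $P'$. By Lemma \ref{lem:forms}, the restriction of $\cL(Y^\fh)$ to $P$ is $\bigoplus\C\omega_i$, summed over the singular branches. Among the nonzero elements of this space, the multiples of the $\omega_i$ are those whose generic kernel is maximal under inclusion.

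Hence the isomorphism induces a bijection $\pi'$ between the singular branches. The tangent bundle of the factor $Y_i$ is generically $\bigcap_{j\ne i}\ker\omega_j$. So the isomorphism matches the factors, and $Y_i\cong Y'_{\pi'(i)}$.

By Katz's theorem \cite[Appendix]{HRV}, a polynomial point count is the $E$-polynomial of the complex variety. Thus \eqref{eq:count} gives
\[
Z_{\beta_i}(u)=\frac{u^{\dim Y_i}\,E(Y_i;u^{-1})}{1-u}.
\]
By Proposition \ref{prop:branch}, $\pi'$ preserves the characteristic exponents.

\smallskip\noindent\emph{Comparison of the two bijections.}
If $r\le2$, any extension of $\pi'$ to all branches preserves the intersection numbers, and we are done. Let $r\geq3$. Let $\xi\in\fh$ be the field which scales only the branch $i$, and let $I$ be the set of the other branches. The isomorphism maps $\xi$, up to sign, to the corresponding field for $\pi(i)$.

By \eqref{eq:fixed}, the zero locus of $\xi$ is the product of $X(\beta_i)$, $X(\beta_I)$ and a torus. The algebra $\fh$ acts trivially on $X(\beta_i)$ and nontrivially on $X(\beta_I)$. By Lemmas \ref{lem:forms} and \ref{lem:h}, the logarithmic forms on this locus whose contraction with $\fh$ vanishes restrict to exactly $\C\omega_i$ on $P$. This space is zero if and only if the branch $i$ is smooth. Hence $\pi$ extends $\pi'$, and it preserves both the intersection numbers and the characteristic exponents. \qed

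\subsection{Proof of the Main Theorem}
Let $\beta_1$ and $\beta_2$ be the braids of the two singularities. Corollary \ref{cor:forward}, applied to $D_1$ and $D_2$ with the same braid $\beta_1$, shows that (i) implies (ii) and (iii). The oriented link of a singularity determines its topological type, so (iii) implies (i).

Two cluster varieties of really full rank with mutation equivalent mutable parts are isomorphic up to torus factors \cite[Section 5]{LS}. Principal coefficients have really full rank, so (ii) implies (iv). By the same fact, (C2) and Corollary \ref{cor:forward}, the cluster variety of $Q(D_s)$ is isomorphic to $X(\beta_s)$ up to torus factors, for $s=1,2$. Thus (iv) implies (i) by Theorem \ref{thm:torelli}. \qed

\end{document}
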